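\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Rm}{\mathbb R}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\Tm}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\be}{\mathbf e}
\newcommand{\bM}{\mathbf M}
\newcommand{\bGamma}{\boldsymbol\Gamma}
\newcommand{\sD}{\mathsf D}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{Im}}
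\newcommand{\jb}[1]{\langle #1\rangle}

\title{Continuum limit of the four-dimensional Anderson model at critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger operator on the four-dimensional torus whose potential is $\sqrt g$ times white noise mollified at scale $\eps$. When $g|\ln\eps|$ is a small constant, the Green's function is known to have a deterministic limit and Gaussian fluctuations. The formula for their variance blows up at $g|\ln\eps|=2\pi^2$. We prove that the model has a random continuum limit at this critical value. For suitable parameters with $g_\eps|\ln\eps|\to2\pi^2$, and after the energy is shifted and rescaled by $|\ln\eps|^{-1/4+o(1)}$, the resolvent converges in law. The limit is not Gaussian, and the same limit is obtained for every mollifier. The proof is a non-perturbative renormalization argument. Bound states at small scales are shown to be negligible by comparing the sharp Sobolev constant with the rate at which the effective coupling flows.
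\end{abstract}

\paragraph{keywords:} Anderson Hamiltonian, large random potential, white noise, critical dimension, renormalization group, asymptotic freedom

\paragraph{AMS:} 35R60, 60H25, 82B28, 82B44.

\section{Introduction}

Let $\xi$ be white noise on $\Tm=\Rm^4/\Zm^4$. A \emph{mollifier} is a smooth function $\rho\geq0$ of integral one, supported in the unit ball, and invariant under permutations and sign changes of the coordinates. Set $\rho_\eps=\eps^{-4}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$. We are interested in the limit as $\eps\to0$ of the operator
\begin{equation}\label{eq:H}
H_\eps=-\Delta-\sqrt g\,\xi_\eps-m\qquad\mbox{on }L^2(\Tm),
\end{equation}
where $g>0$ and $m\in\Rm$ are deterministic and depend on $\eps$.

The potential has the form $\sqrt g\,\eps^{-2}q(x/\eps)$ with $q$ a Gaussian field of short range. The choice $g\sim\eps^2$ is the scaling of Bal \cite{Bal}. There the potential is replaced by a constant in the limit, and randomness survives only in a small Gaussian corrector. We show that a much larger potential produces a limit that is itself random.

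\begin{theorem}\label{thm:conv}
There is a family of random variables $\cG(z;f,f')$, indexed by $\im z>0$ and real $f,f'\in C^\infty(\Tm)$, with the following property. For every mollifier, there exist $g=g_\eps$, $m=m_\eps$ and $\tau_\eps>0$ with
\begin{equation}\label{eq:scalings}
g_\eps|\ln\eps|\to2\pi^2,\qquad \tau_\eps=|\ln\eps|^{-\frac14+o(1)},
\end{equation}
such that, in the sense of finite dimensional distributions,
\begin{equation}\label{eq:conv}
\big(f,(H_\eps-\tau_\eps z)^{-1}f'\big)\xrightarrow{\ \eps\to0\ }\cG(z;f,f').
\end{equation}
After the left side is multiplied by a suitable deterministic factor tending to $1$, expectations of $C_b^2$ functions of finitely many of these variables converge at a rate $O(\eps^\kappa)$, where $\kappa>0$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:nongauss}
The family $\cG$ in theorem \ref{thm:conv} can be chosen so that, for some $z$, the variable $\cG(z;1,1)$ is neither deterministic nor Gaussian.
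\end{theorem}

No subsequence is extracted in \eqref{eq:conv}, and the resolvent is neither centered nor magnified. Thus $\cG$ is a renormalized resolvent for the Laplacian with white noise potential in its critical dimension. The parameters $g_\eps$ and $m_\eps$ are defined implicitly, by matching conditions. We work at non-real energies and do not study the spectrum associated with $\cG$.

The following heuristic picture guides the proof. Once the scales below $h$ are eliminated, the potential resembles white noise of intensity $g(h)\approx2\pi^2/|\ln h|$. The sharp Sobolev inequality on $\Rm^4$ \cite{Talenti} reads
\begin{equation}\label{eq:sob}
\|\nabla u\|_2^2\geq \mathsf S\|u\|_4^2,\qquad \mathsf S^2=32\pi^2/3,
\end{equation}
so a well binds a state only if its $L^2$ norm exceeds $\mathsf S$. A box of side $h$ should therefore contain a bound state of width $h$ with probability about $\exp(-\mathsf S^2/2g(h))=h^{8/3}$. There are $h^{-4}$ boxes, so such states occur at all small scales, and one cannot hope for a convergent Neumann series. However, each of them changes the resolvent by about $h^2$. Their total effect is $h^{-4+8/3+2}=h^{2/3}$, which is summable over scales. The construction rests on the inequality $\frac83>2$.

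The paper is organized in four further sections. Section \ref{sec:flow} eliminates the scales one at a time, with a truncation that suppresses bound states. Section \ref{sec:moments} computes the flow of the coupling and shows that the truncated flow forgets the mollifier at a polynomial rate. Section \ref{sec:bound} estimates the probability of a bound state and removes the truncation. The theorems are proved in section \ref{sec:limit}.

The dichotomy between homogenized and stochastic limits for large potentials was analyzed in \cite{Bal,Bal2}; see \cite{GB} for non-Gaussian potentials. In dimensions two and three, the operator with white noise potential was constructed in \cite{AC,Labbe} by methods that require subcriticality. In dimension four, with $g=\lambda^2/|\ln\eps|$, Gabriel and Rosati \cite{GR} obtained Gaussian fluctuations term by term in the perturbation series, with variance proportional to $(2\pi^2-\lambda^2)^{-1}$. Deng and Shen \cite{DS} proved this central limit theorem for the actual Green's function when $\lambda$ is small. They left open whether a transition to a non-Gaussian limit exists. Theorems \ref{thm:conv} and \ref{thm:nongauss} produce such a limit at $\lambda=\sqrt2\pi$. It is a counterpart, for time-independent noise, of the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ}.

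Several ideas come from elsewhere. In physics, \eqref{eq:H} is treated as a zero-component $\varphi^4$ theory with negative coupling, in which the bound states are instantons; see Suslov \cite{Suslov}. Gaw\c edzki and Kupiainen \cite{GK} used the asymptotic freedom of negative coupling to construct a hierarchical $\varphi^4_4$ theory. The exponent $\frac14$ is that of the weakly self-avoiding walk \cite{BBS}. Iterated Schur complements are used in \cite{BFS}. Our two-norm estimate is modeled on the Lasota--Yorke inequalities of \cite{KL}. The Gaussian integration by parts is that of the Malliavin--Stein method \cite{NP}. The combination of weak $L^1$ bounds with resampling comes from localization theory \cite{AENSS}.

\section{Coarse graining and truncated flow}\label{sec:flow}

We write $\jb x=1+|x|$ and $\gamma=1/|\ln\eps|$. Rapid decay means decay faster than every power. The parameter $\eps$ is always small in terms of all fixed quantities.

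\subsection{Elimination of small scales}

Let $\varphi$ be the tensor product Meyer scaling function \cite{Meyer}. Its integer translates $\varphi_x$ are orthonormal. Its Fourier transform is smooth, has the symmetries of the cube, equals $1$ for $|p|_\infty\leq2\pi/3$, and vanishes for $|p|_\infty\geq4\pi/3$. Define a convolution operator $A$ on $\ell^2(\Zm^4)$ and a Schwartz function $\psi$ by
\[
\hat A(p)^{-1}=\sum_{k\in\Zm^4}\frac{\hat\varphi(p+2\pi k)^2}{|p+2\pi k|^2},\qquad \hat\psi(p)=\frac{\hat A(p)\hat\varphi(p)}{|p|^2}.
\]
The symbol $\hat A$ is smooth and comparable to $|p|^2$ on $[-\pi,\pi]^4$. For $|p|_\infty\leq2\pi/3$ we have $\hat A(p)=|p|^2$ and $\sum_xe^{ip\cdot x}\psi_x(y)=e^{ip\cdot y}$, where $\psi_x=\psi(\cdot-x)$. Moreover $(u,Au)=\|\nabla\sum u_x\psi_x\|_2^2$.

For $\ell\geq2$ a power of two, set
\[
Q(x,y)=\ell^{-2}\varphi(y/\ell-x),\qquad S(y,x)=\ell^{-2}\psi(y/\ell-x),\qquad \Gamma=(1-SQ)A^{-1}.
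\]
In Fourier variables one checks that $QQ^*=QS=1$, that $AS=\ell^{-2}Q^*A$, and that $SQ=1$ on the frequencies $|p|_\infty\leq2\pi/3\ell$. Thus $A^{-1}$ may be cut off smoothly below frequency $c/\ell$ in the definition of $\Gamma$, and $\Gamma$ annihilates constants. The operator $\Gamma$ inverts the compression of $A$ to $\ker Q$. The Schur complement of $A-X$ on the range of $Q^*$ is $\ell^{-2}(A-\cR_\ell(X))$, where
\begin{equation}\label{eq:R}
\cR_\ell(X)=\ell^2S^*X(1-\Gamma X)^{-1}S,\qquad\mbox{with linear part}\quad\cL_\ell X=\ell^2S^*XS.
\end{equation}
We let $\cR_1$ be the identity. Then $\cR_{\ell'}\cR_\ell=\cR_{\ell\ell'}$. Schur complements are monotone and homogeneous, so $\cR_\ell$ preserves the inequalities $\pm X\leq\theta A$ for $\theta<1$.

The passage from the continuum to the lattice is similar. Set $S_\infty u=\sum u_x\psi_x$, $(Q_\infty f)_x=(\varphi_x,f)$ and $\Gamma_\infty=(1-S_\infty Q_\infty)(-\Delta)^{-1}$. If $\|V\|_\infty\leq c_0:=1/(2\|\Gamma_\infty\|)$, the Schur complement of $-\Delta-V$ is $A-\cR_\infty(V)$, where
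\[
\cR_\infty(V)=S_\infty^*V(1-\Gamma_\infty V)^{-1}S_\infty,\qquad\mbox{with linear part}\quad T[V](x,y)=\int V\psi_x\psi_y.
\]

Let $\ad^j$ denote the $j$-fold commutator with any one coordinate. Fix constants $C_j^0$ that bound $\|\ad^j\cR_\infty(V)\|$ for $\|V\|_\infty\leq c_0$, and $\|\ad^jT[V]\|$ for $\|V\|_2\leq10$. A matrix is \textbf{stable} if it equals $\cR_\ell(X)$ for some $\ell\geq1$ and some real symmetric $X$ with $\pm X\leq0.97A$ and $\|\ad^jX\|\leq C^0_j$ for all $j$. Since $10\pi^2/\mathsf S^2=\frac{15}{16}<0.97^2$, inequality \eqref{eq:sob} shows that
\begin{equation}\label{eq:stable}
\|V\|_2^2\leq10\pi^2\quad\Longrightarrow\quad T[V]\mbox{ is stable, and so is }\cR_\infty(V)\mbox{ if }\|V\|_\infty\leq c_0.
\end{equation}

\subsection{Truncation}

Set $J=A+\delta_0\ell^{-2}$, with $\delta_0>0$ an absolute constant such that $J\leq1.001A$ on $\ker Q$. We take $\ell=L$, a large power of two. For constants $D_j$ to be chosen, let $\cX$ be the convex set of real symmetric matrices with $\|\ad^jX\|\leq D_j$ for all $j\geq0$. Fix $\vartheta\in C_c^\infty(\Rm)$ with $|\vartheta|\leq0.99$ and $\vartheta(t)=t$ for $|t|\leq0.98$.

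Let $\beta$ be a symmetric matrix supported in the band $|x-y|\leq\sqrt L$, with entries bounded by $L^{-20}$. It will be an auxiliary noise, whose purpose appears in section \ref{sec:removal}. For $X\in\cX$ and a further constant $D_*$, define
\begin{gather*}
O(x,y)=1_{|x-y|\leq\sqrt L}\,X(x,y)+\beta(x,y),\qquad
O^c(x,y)=\frac{D_*}{\jb{x-y}^{10}}\,\vartheta\Big(\frac{\jb{x-y}^{10}O(x,y)}{D_*}\Big),\\
W=O-J^{\frac12}\vartheta\big(J^{-\frac12}O^cJ^{-\frac12}\big)J^{\frac12},\qquad \hat X=X-W,\\
\cR(X,\beta)=\cR_L(\hat X),\qquad \Psi=L(1-\Gamma\hat X)^{-1}S.
\end{gather*}
Note that $W$ is a function of $O$ alone. A site $x$ is \textbf{regular} for $X$ if there is a stable $X'$ such that $|X-X'|\leq\theta_0$ on all entries whose two indices lie within distance $b_0$ of $x$.

\begin{lemma}\label{lem:step}
The constants $D_*,D_j,L,b_0,\theta_0$ can be chosen so that the following holds uniformly in $X\in\cX$ and $\beta$.

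(a) The matrices $A$, $\cR_\infty(V)$, $\cR(X,\beta)$ and all stable matrices belong to $\frac12\cX$. The entries of $\cR$, $W$, $\Psi$, and their partial derivatives of any order in $(X,\beta)$, are bounded and decay rapidly in the diameter of the set of indices involved. Here a coarse index $x$ is placed at $Lx$.

(b) There is a fixed kernel $w(y,x)$, rapidly decaying in $x-y/L$, such that
\[
\sum_xw(y,x)\leq\tfrac14,\qquad|\Psi(y,x)|\leq w(y,x),\qquad\Big|\frac{\partial\cR(x,x')}{\partial X(y,y')}\Big|\leq w(y,x)w(y',x').
\]

(c) If all sites are regular, then $W=0$. If all sites within distance $b$ of $x$ are regular, then $|W(x,y)|\leq C_jb^{-j}$ for all $y$ and $j$.
\end{lemma}

Part (b) says that a change of the potential at one site is damped, however large the potential is nearby. The lemma is proved at the end of this section. From now on $L$ is fixed and $\cL=\cL_L$.

\subsection{The effective potentials}\label{sec:eff}

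Let $\cV_n\subset L^2(\Tm)$ be spanned by the periodizations of $L^{2n}\varphi(L^n\cdot-x)$. We identify $\cV_n$ with $\ell^2(\Zm^4/L^n\Zm^4)$ and call $n$ the \emph{level}. The space $\cV_0$ consists of the constants. Matrices at level $n$ are indexed by $\Zm^4$, commute with translations by $L^n\Zm^4$, and act on periodic sequences.

Let $M$ be the largest integer with $L^{-M}\geq\eps$. Let $N$ be the smallest integer with $\eps L^N\geq\ell_0$, where $\ell_0$ is a large constant depending on $\rho$. Set
\[
V=L^{-2N}(\sqrt g\,\xi_\eps+m)(L^{-N}\cdot),\qquad \hat V=c_0\vartheta(V/c_0).
\]
We will have $g\leq4\pi^2\gamma$ and $L^{-2N}m=o(1)$. The pointwise variance of $V$ is then $O(\gamma\ell_0^{-4})$, and we choose $\ell_0$ so that $\P(\hat V\neq V)\leq\eps^{100}$.

Let $\beta_n$ have band entries $L^{-21}\arctan U_n(x,y)$. The $U_n(x,y)$ are standard Gaussian variables, independent of $\xi$ and of each other apart from symmetry and periodicity. We place $U_n(x,y)$ at the point $L^{-n}(x+y)/2$ and call $(\xi,U)$ \emph{the noise}. The \textbf{flow} is
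\begin{equation}\label{eq:flow}
A-X_N=c_N\big(A-\cR_\infty(\hat V)\big),\qquad A-X_{n}=c_n\big(A-\cR(X_{n+1},\beta_{n+1})\big).
\end{equation}
By stationarity and cubic symmetry, $\E X_n$ is a convolution with symbol $\mu_n+\zeta_n|p|^2+O(|p|^4)$. The deterministic constant $c_n$ is chosen so that $\zeta_n=0$. We set
\[
\alpha_n=c_n\cdots c_N,\qquad g_n=L^{-4n}\,{\rm Var}\sum_eX_n(e),
\]
where $e=(x,y)$ runs over the entries modulo the period. Given a constant $K$, the flow is \textbf{admissible} down to level $n_0$ if $\gamma<g<4\pi^2\gamma$, $L^{-2N}|m|<\gamma^{3/4}$, and
\begin{equation}\label{eq:adm}
|c_n-1|<\tfrac1{10},\qquad|\mu_n|<\gamma^{3/4},\qquad\gamma<g_n<K\gamma,\qquad n_0\leq n\leq N.
\end{equation}
In particular $X_n\in\cX$ at these levels.

We will also use \textbf{mixed flows}. Take $(\rho,\eps)$ and $(\rho',\eps')$ with $\eps=L^{-M}$ and $\eps/L\leq\eps'\leq\eps$. Run both flows down to level $M$ with the same $g$, $m$ and noise. Then continue \eqref{eq:flow} from $(1-s)X_M+sX_M'$, where $0\leq s\leq1$.

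\paragraph{Relation with $H_\eps$.} For an unmixed flow, let $W_n,\hat X_n,\Psi_n$ be the matrices associated with $(X_n,\beta_n)$. We regard $W_n$ as an operator on $\cV_n$, extended by zero, and define
\begin{equation}\label{eq:hybrid}
H^{(n)}=H_\eps+\sum_{n<i\leq N}\alpha_i^{-1}L^{2i}W_i.
\end{equation}
Suppose that $\hat V=V$. By induction, the Schur complement of $H^{(n)}$ on $\cV_n$ is $\alpha_n^{-1}L^{2n}(A-X_n)$. The corresponding extension operator $\cE_n:\cV_n\to L^2$ is given by $\cE_N=(1-\Gamma_\infty\hat V)^{-1}S_\infty$, rescaled to $\Tm$, and by $\cE_{n-1}=L^{-1}\cE_n\Psi_n$. The inverse of the compression of $H^{(n)}$ to $\cV_n^\perp$ is
\begin{equation}\label{eq:chol}
\bGamma_n=L^{-2N}(1-\Gamma_\infty\hat V)^{-1}\Gamma_\infty+\sum_{n<i\leq N}\alpha_iL^{-2i}\cE_i(1-\Gamma\hat X_i)^{-1}\Gamma\cE_i^*.
\end{equation}
We set $B_n=\cE_n^*\cE_n$. Then $B_n\geq1$ and $B_{n-1}=L^{-2}\Psi_n^*B_n\Psi_n$.

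\paragraph{Locality.} Let $w_k$ be the matrix product of $k$ copies of $2w$. The displacement $x-y/L^k$ is a sum of one-step displacements with geometrically decreasing coefficients. Lemma \ref{lem:step}(b) therefore gives
\begin{equation}\label{eq:wk}
w_k(y,x)\leq C_j2^{-k}\jb{x-y/L^k}^{-j},
\end{equation}
with $C_j$ independent of $k$. The derivative of $k$ steps of the flow is bounded by $w_k(y,x)w_k(y',x')$.

A random kernel is \textbf{local} if it obeys a deterministic rapidly decaying bound, and changes by at most $C_jb^{-j}$, for every $j$, when the noise is modified at distance more than $b$ from its indices. Distances are measured in lattice units.

The matrices $X_n$ are local, uniformly in $n$. Indeed, let $\theta_n(b)$ be the largest change of an entry when $V$ and the $\beta_i$ are modified beyond distance $b$. Lemma \ref{lem:step}(a) gives
\begin{equation}\label{eq:loc}
\theta_{n-1}(b)\leq C_jb^{-j}+C\,\theta_n(Lb/2),
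\end{equation}
with $C$ independent of $j$. This propagates a bound $C_j'b^{-j}$ as soon as $C(L/2)^{-j}\leq\frac12$. Hence $W_n$, $\Psi_n$ and the derivatives of $\cR$ at $(X_n,\beta_n)$ are local too. For $n\leq M$ the constants depend only on $L$, since $\rho_\eps$ then has range at most one.

\subsection{Proof of lemma \ref{lem:step}}

In this proof, $C$ and $C_j$ are independent of $\ell$ and $L$. Let $\cH_\pm$ be $\ell^2$ with the norms $\|J^{\pm1/2}u\|$. The \emph{form norm} is the norm from $\cH_+$ to $\cH_-$. Let $\fd$ be the commutator with a coordinate, taken to be $y_i/\ell$ on the fine lattice and $x_i$ on the coarse lattice. The Fourier representations show that
\[
\fd^jJ:\cH_+\to\cH_-,\qquad\fd^j\Gamma:\cH_-\to\cH_+,\qquad\fd^j(\ell S):\ell^2\to\cH_+
\]
have norms at most $C_j$. For a symmetric $X$ and a function $\chi$,
\begin{equation}\label{eq:comm}
(u,[\chi,X]v)=\tfrac12\sum_{y,y'}X(y,y')\big(\chi(y)-\chi(y')\big)\big(u(y)v(y')-u(y')v(y)\big).
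\end{equation}
The last factor contains a discrete gradient of $u$ or $v$. So $\fd X$ has form norm at most $C$ if $|X(y,y')|\leq C\jb{y-y'}^{-10}$. For every $j$, the form norm of $\fd^jX$ is at most $C\ell^{2-j}\|\ad^jX\|$.

If $\pm X\leq0.995J$, then $\|\Gamma^{1/2}X\Gamma^{1/2}\|\leq0.997$, so $(1-\Gamma X)^{-1}$ is bounded on $\cH_+$. Applying the Leibniz rule to \eqref{eq:R}, we find that stable matrices satisfy $\|\ad^jX\|\leq C_j$. We choose $D_*$ so that their entries are at most $\frac12D_*\jb{x-y}^{-10}$.

\emph{Part (a).} Since $O^c$ is supported in the band, $\fd^jO^c$ has form norm at most $C_j$ for $j\geq1$. The Helffer--Sj\"ostrand formula \cite{Davies} gives
\begin{equation}\label{eq:HS}
\hat X=(X-O)+\int JR_\lambda J\,\omega(d\lambda),\qquad R_\lambda=(O^c-\lambda J)^{-1}.
\end{equation}
Here $\omega$ is a compactly supported complex measure on $\mathbb C$ that integrates every negative power of $|\im\lambda|$, and $\|R_\lambda\|_{\cH_-\to\cH_+}\leq|\im\lambda|^{-1}$. Hence $\fd^j$ of the integral has form norm at most $C_j$.

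Next, $\|X-O\|\leq CD_{12}L^{-4}$, and $\fd^j(X-O)$ has form norm at most $C(D_j+D_{12})/L$. For $j\leq4$ this follows from $|X(y,y')|\leq CD_{12}|y-y'|^{-12}$. For $j\geq5$ it holds because restriction to the band multiplies operator norms by at most $CL^2$. Thus $\pm\hat X\leq0.995J$ for large $L$.

The Leibniz rule now bounds $\|\ad^j\cR\|$ by $C\|\fd^j\hat X\|$, with $C$ independent of $j$, plus a polynomial in the form norms of the lower commutators. We first choose $D_0,\ldots,D_{20}$ using the bounds that hold when $C(D_j+D_{12})/L\leq1$. We then take $L$ large. Finally we choose $D_{21},D_{22},\ldots$ inductively, which is possible because $D_j$ enters the $j$th bound with the coefficient $C/L$. This gives the inclusions in (a). Differentiating \eqref{eq:R} and \eqref{eq:HS} produces products of operators all of whose commutators are bounded, which gives the decay.

\emph{Part (b).} Fix $y_0$ and let $\chi(y)=(1-2\ln\jb{y-y_0}/\ln L)_+$. Then
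\[
|\chi(y)-\chi(y')|\leq \frac{C\jb{y-y'}^2}{\jb{y-y_0}\ln L}.
\]
By \eqref{eq:comm} and Hardy's inequality on $\Zm^4$, the commutators $[\chi,J]$ and $[\chi,O^c]$ have form norm at most $C/\ln L$. By \eqref{eq:HS}, so does $[\chi,\hat X]$.

The column $u=\Psi\delta_x$ has $\|u\|_{\cH_+}\leq C$ and solves
\[
(J-\hat X)u=v,\qquad v=L^{-1}Q^*(A-\cR)\delta_x+\delta_0L^{-2}u,\qquad\|v\|_2\leq C/L.
\]
Hardy's inequality gives $\|\chi v\|_{\cH_-}\leq CL^{-1/2}$. Since $J-\hat X\geq0.005J$, we obtain $\|\chi u\|_{\cH_+}\leq C/\ln L$. The Sobolev embedding $\cH_+\subset\ell^4$ then yields
\[
|\Psi(y_0,x)|\leq C\min\big(1/\ln L,\ \jb{x-y_0/L}^{-20}\big),
\]
where the second bound comes from $\fd^{20}\Psi$. Commuting $\chi$ with $R_\lambda J$ gives the same estimate for $\Psi_\lambda=R_\lambda J\Psi$, up to a power of $|\im\lambda|^{-1}$.

The derivative of $\cR$ in a direction $Y$ is $\Psi^tY_1\Psi-\int\Psi_\lambda^tY_2\Psi_\lambda\,\omega(d\lambda)$, where $|Y_i|\leq C|Y|$ entrywise. This gives (b) with $\sum_xw(y,x)\leq C(\ln L)^{-1/2}$.

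\emph{Part (c).} Suppose that the sites within distance $b\gg b_0$ of $x$ are regular. Let $\chi$ be a smooth cutoff to this ball, equal to $1$ on the ball of half the radius, with $\sqrt{1-\chi^2}$ smooth. For a smooth partition $\sum\chi_i^2=1$ at scale $r$, and $Y$ with rapidly decaying entries, we have $\|Y-\sum\chi_iY\chi_i\|\leq Cr^{-2}$. Using this at the scales $b_0$ and $b$ gives
\[
\pm\chi X\chi\leq0.97A+C(b_0^{-2}+b_0^4\theta_0).
\]
Take $b_0$ large and then $\theta_0$ small. The matrix $O$ built from $\chi X\chi$ then satisfies $O^c=O$ and $\pm O\leq0.98J$, so its $W$ vanishes. The decay of $\partial W/\partial O$ gives the claim. If all sites are regular, take $\chi=1$. \qed

\section{Analysis of the truncated flow}\label{sec:moments}

All flows in this section are admissible and may be mixed. Unless stated otherwise, constants may depend on $K$ and on the mollifiers.

\subsection{A two-norm inequality}

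A \emph{tensor} of order $r$ at level $n$ is a family $Z(\be)$, $\be=(e_1,\ldots,e_r)$, of functions of the noise that is covariant under lattice translations. Each entry $e_i$ is taken modulo the period. Let $d(\be)$ be the smallest diameter of a representative of $\be$. Let $\E_{\be,b}$ be the conditional expectation given the noise within distance $b$ of the indices. For large exponents $\fp,\fq$, set
\begin{gather*}
\|Z\|_*=\sup_\be\Big(\jb{d(\be)}^\fp\|Z(\be)\|_{L^\fq}+\sup_{b\geq1}b^\fp\|Z(\be)-\E_{\be,b}Z(\be)\|_{L^\fq}\Big),\\
\|Z\|_1=\sup_\be\E|Z(\be)|,\qquad\Sigma(Z)=L^{-4n}\sum_\be\E Z(\be).
\end{gather*}
Error terms for tensors are measured in $\|\cdot\|_*$. Local kernels act boundedly in this norm. Joint cumulants of up to four tensors are bounded by a constant times the product of their norms, because functions of the noise in disjoint regions are independent.

Let $T_r(\be)=\int\prod_i\psi_{x_i}\psi_{y_i}$, periodized in each entry. Thus $T_1=T[1]$, $T_2$ is the covariance of $T[\xi]$ for a periodic white noise $\xi$, and $\Sigma(T_r)=1$. The map $\ell^{2r-4}\cL_\ell^{\otimes r}$ fixes $T_r$ and preserves $\Sigma$. For deterministic $Z$ and $r\leq4$, a first order Taylor expansion of $\psi$ and a Riemann sum give
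\begin{equation}\label{eq:lin}
\|\ell^{2r-4}\cL_\ell^{\otimes r}Z-\Sigma(Z)T_r\|_*\leq C\ell^{-1}\|Z\|_*.
\end{equation}
A convolution with cubic symmetry can be written as $\mu T_1+\zeta A+Z^\circ$, where $Z^\circ$ has symbol $O(|p|^4)$. Expanding to fourth order gives
\begin{equation}\label{eq:lin1}
\cL_\ell T_1=\ell^2T_1,\qquad\cL_\ell A=A,\qquad\|\cL_\ell Z^\circ\|_*\leq C\ell^{-2}\|Z^\circ\|_*,
\end{equation}
and the symbol of $\cL_\ell Z^\circ$ is again $O(|p|^4)$.

\begin{lemma}\label{lem:LY}
Consider $k$ linear maps between consecutive levels below $M$, with local kernels bounded by $4w(y,x)w(y',x')$. Let $\Phi^k$ be their composition, or its tensor square. For all sufficiently large $\fp$ and $\fq$,
\[
\|\Phi^kZ\|_*\leq C2^{-k/2}\|Z\|_*+C_k\|Z\|_1.
\]
The constants depend only on $L,\fp,\fq$ and the locality constants, and $C$ is independent of $k$.
\end{lemma}

\begin{proof}
Let $\ell=L^k$ and $b=2^{k/100}$. Consider the sum of $|Z(\be)|$ over all $\be$ whose first index lies in a given cube of side $\ell$. Replacing $Z(\be)$ by $1_{d(\be)\leq b}\E_{\be,b}Z(\be)$ changes this sum by at most $C\ell^4b^{12-\fp}\|Z\|_*\leq C\|Z\|_*$ in $L^\fq$. The new terms split into $Cb^{16}$ families, each made of at most $\ell^4$ independent variables. By Rosenthal's inequality, the sum has $L^\fq$ norm at most
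\[
Cb^{16}\big(\ell^4\|Z\|_1+\ell^{4/\fq}\|Z\|_*\big).
\]
Take $\fq$ so large that $\ell^{4/\fq}\leq b$. Summing over cubes with \eqref{eq:wk} gives
\[
\|\Phi^kZ(\be)\|_{L^\fq}\leq C2^{-4k/5}\|Z\|_*+C_k\|Z\|_1.
\]
This controls the terms of $\|\Phi^kZ\|_*$ in which the diameter, or the conditioning radius, is a number $D$ with $D^\fp\leq2^{k/4}$.

For larger $D$, a contribution must involve either one of the kernels at distance of order $D$, or $Z$ at distance of order $\ell D$. It is therefore at most $\ell^{40}(C_jD^{-j}+C(\ell D)^{-\fp})\|Z\|_*$ for every $j$. For large $j$, this is at most $C2^{-k}D^{-\fp}\|Z\|_*$.
\end{proof}

\subsection{Moments and running coupling}

\begin{proposition}\label{prop:mom}
For all large $\fp,\fq$, and uniformly in $n_0\leq n\leq N$,
\begin{gather}
\|X_n\|_*\leq C\sqrt\gamma,\qquad\E X_n=\mu_nT_1+O(\gamma),\qquad\mu_{n-1}=L^2\mu_n+O(\gamma),\label{eq:mom}\\
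c_n=1+O(\gamma),\qquad\alpha_n=1+O(\sqrt\gamma),\qquad\frac1{g_n}=\frac1g-\frac{(N-n)\ln L}{2\pi^2}+o(1/\gamma).\label{eq:run}
\end{gather}
\end{proposition}

\begin{proof}
The number $N-M$ is bounded. For $n\geq M$, Taylor's formula shows that $X_n=\cL^{N-n}T[V]+O(\gamma)$. Hence $\mu_n=L^{-2n}m+O(\gamma)$ and $g_n=g+O(\gamma^{3/2})$ at these levels.

Write $X_n=\cL X_{n+1}+\cN_n$, and assume that $\|X_i\|_*\leq K'\sqrt\gamma$ for $i>n$. The truncation is inactive near $X=0$. So Taylor's formula gives $c_n=1+O(\gamma)$ and $\cN_n=O(\gamma)$, with $\fq/2$ in place of $\fq$ and constants depending on $K'$. The claims on the mean follow from \eqref{eq:lin1}. The cumulants $\kappa_{r,n}$ of $X_n$ satisfy
\[
\kappa_{r,n}=\cL^{\otimes r}\kappa_{r,n+1}+O(\gamma^{(r+1)/2}),\qquad r=2,3,4.
\]
Since $\Sigma(\kappa_{2,n})=g_n$, \eqref{eq:lin} gives $g_n=g_{n+1}+O(\gamma^{3/2})$ and
\begin{equation}\label{eq:cum}
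\kappa_{r,n}=1_{r=2}\,g_nT_2+O(\gamma^{(r+1)/2})+O(\gamma^{r/2}L^{n-N}).
\end{equation}
The last constant is independent of $K'$. Therefore $\|X_n\|_1\leq C\sqrt\gamma$ with $C$ independent of $K'$, when $\eps$ is small. Now write $\cR(X,\beta)=\big(\int_0^1\cR'(tX,\beta)dt\big)X$ and apply lemma \ref{lem:LY} with a fixed large $k$:
\[
\|X_n\|_*\leq\tfrac12\|X_{n+k}\|_*+C\|X_{n+k}\|_1+O(\gamma).
\]
This closes the induction for $K'$ large, and proves \eqref{eq:mom}.

The last term in \eqref{eq:cum} matters only at the first $O(|\ln\gamma|)$ levels. These contribute $O(\gamma|\ln\gamma|)$ to $\ln\alpha_n$ and $o(1/\gamma)$ to $1/g_n$, so we disregard them.

Up to $O(\gamma^{3/2})$, the constant $c_{n-1}-1$ is the coefficient of $|p|^2$ in the symbol of $g_n\cL\,\E\{T[\xi]\Gamma T[\xi]\}$. This matrix is $T[v]$ for a $\Zm^4$-periodic function $v$. Its symbol is constant near $p=0$, because $\psi$ reproduces plane waves. Hence $c_{n-1}=1+O(\gamma^{3/2})$, and $\alpha_n=1+O(\sqrt\gamma)$.

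It remains to follow $g_n$ over $k$ steps, with $\ell=L^k$ fixed. Let $\Gamma$ correspond to the ratio $\ell$, and let $\tilde X=X_n-\E X_n$. Since $\Gamma(\E X_n)1=0$,
\[
g_{n-k}=L^{-4n}\,{\rm Var}\big(1,(\tilde X+\tilde X\Gamma\tilde X+\tilde X\Gamma\tilde X\Gamma\tilde X)1\big)+O_\ell(\gamma^{9/4}).
\]
The covariance of the first two terms involves only $\kappa_{3,n}$. It is $O(\gamma^2)$ uniformly in $\ell$, because the entries of $\Gamma$ are uniformly bounded. In the terms of degree four, \eqref{eq:cum} lets us replace $\tilde X$ by $\sqrt{g_n}\,T[\xi]$.

Since $\Gamma1=0$, only four Wick contractions survive. Two come from the variance of the quadratic term, and two from twice the covariance of the linear and cubic terms. Each equals $g_n^2$ times the squared Hilbert--Schmidt norm per unit volume of $S_\infty\Gamma S_\infty^*$, which is
\begin{equation}\label{eq:bubble}
\int_{1/\ell<|p|<1}\frac{dp}{(2\pi)^4|p|^4}+O(1)=\frac{\ln\ell}{8\pi^2}+O(1).
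\end{equation}
Thus
\begin{equation}\label{eq:beta}
g_{n-k}=g_n+g_n^2\Big(\frac{\ln\ell}{2\pi^2}+O(1)\Big)+O_\ell(\gamma^{9/4}).
\end{equation}
We sum the increments of $1/g_n$, let $\eps\to0$, and then let $\ell\to\infty$. This gives \eqref{eq:run}.
\end{proof}

Solving the recursion for $\mu_n$ backward gives
\begin{equation}\label{eq:muback}
|\mu_n|\leq C\gamma+L^{-2(n-n_0)}|\mu_{n_0}|.
\end{equation}

\subsection{Marginal directions}

Let $\Phi^k$ be $k$ steps of either $Z\mapsto L^{-2}\Psi_n^*Z\Psi_n$, on tensors of order $r=1$, or $(c_{n-1}\cR'(X_n,\beta_n))^{\otimes2}$, on tensors of order $r=2$. Write $Z^\bullet=Z-\Sigma(Z)T_r$. Let $\sD$ be the Malliavin derivative with respect to the noise, and set $\nu_n=\Sigma(B_n)\geq1$.

\begin{lemma}\label{lem:marg}
(a) If $k$ exceeds a constant depending only on $L,\fp,\fq$, and $Z$ is at level $n\leq M$, then
\begin{align*}
\|(\Phi^kZ)^\bullet\|_*&\leq\tfrac14\|Z^\bullet\|_*+C_k\sqrt\gamma\,|\Sigma(Z)|,\\
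|\Sigma(\Phi^kZ)-\Sigma(Z)|&\leq C_k\sqrt\gamma\,\|Z^\bullet\|_*+C_k(\gamma+|\mu_n|)|\Sigma(Z)|.
\end{align*}

(b) We have $\|B_n\|_*\leq C$ and $\ln\nu_n=\frac14\ln(g_n/g)+o(1)$.

(c) In $L^\fq$, the vector $\sD X_n(e)$ is $O(\sqrt\gamma\jb{d(e)}^{-j})$ for every $j$. It changes by $O(\sqrt\gamma\,b^{-j})$ when we apply $\E_{e,b}$ and discard its components at distance more than $b$ from $e$.
\end{lemma}

\begin{proof}
(a) Let $\Phi_0=L^{2r-4}\cL^{\otimes r}$. By Taylor's formula, the kernel of $\Phi^k-\Phi_0^k$ is $O_k(\sqrt\gamma)$ and its expectation is $O_k(\gamma+|\mu_n|)$. This gives the second inequality, and the first one when $Z=T_r$.

Now let $\Sigma(Z)=0$. The mean of $\Phi_0^jZ$ is $O(L^{-j})\|Z\|_*$ by \eqref{eq:lin}. Its entries are averages over $L^{4j}$ sites of variables with summable covariances, so their standard deviation is $O(L^{-2j})\|Z\|_*$. Hence $\|\Phi^jZ\|_1\leq(CL^{-j}+C_j\sqrt\gamma)\|Z\|_*$. For a fixed large $k_0$, lemma \ref{lem:LY} gives
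\[
\|\Phi^{j+k_0}Z\|_*\leq\tfrac12\|\Phi^jZ\|_*+(CL^{-j}+C_j\sqrt\gamma)\|Z\|_*.
\]
So $\|\Phi^kZ\|_*/\|Z\|_*$ is as small as we wish when $k$ is large and $\eps$ is then small.

(b) By (a), the quantity $|\Sigma(Z)|+2C_k\sqrt\gamma\|Z^\bullet\|_*$ grows by a factor $1+O(\gamma+|\mu_n|)$ in $k$ steps. The product of these factors is bounded, by \eqref{eq:muback}. Thus $\|\Phi^jZ\|_*\leq C\|Z\|_*$ for all $j$. Since $B_M=T_1+O(\sqrt\gamma)$, we get $\|B_n\|_*\leq C$ and $B_n^\bullet=O(\sqrt\gamma)$.

In the notation of \eqref{eq:beta}, $\nu_{n-k}=L^{-4n}\E(u,B_nu)+O_\ell(\gamma^{5/4})$ with $u=1+\Gamma\tilde X1+\Gamma\tilde X\Gamma\tilde X1$. The term $\E(1,B_n^\bullet\Gamma\tilde X1)$ contributes $O(\gamma)$, uniformly in $\ell$. The only other correction of this order is $\nu_n\E(\Gamma\tilde X1,T_1\Gamma\tilde X1)$. By \eqref{eq:bubble},
\[
\nu_{n-k}/\nu_n=1+g_n\Big(\frac{\ln\ell}{8\pi^2}+O(1)\Big)+O_\ell(\gamma^{5/4}).
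\]
Comparison with \eqref{eq:beta} proves (b).

(c) The tensor $(\sD X_n(e),\sD X_n(e'))$ is $O(\gamma)$ at level $M$. It evolves by $\Phi$, with an added term quadratic in $\partial_\beta\cR$. That term is $O(\gamma^{10})$, since $\partial_\beta\cR$ vanishes near $X=0$. So the tensor remains $O(\gamma)$, for all large $\fp,\fq$. The second claim follows from the chain rule and the recursion \eqref{eq:loc}, now in $L^\fq$ and with first term $C_j\sqrt\gamma\,b^{-j}$.
\end{proof}

By (b) and the Schur test, the operator norms satisfy
\begin{equation}\label{eq:Bop}
\E\|B_n\|^\fq\leq C_\fq L^{4n}\qquad\mbox{for all large }\fq.
\end{equation}

\subsection{Loss of memory of the mollifier}

\begin{proposition}\label{prop:univ}
There is $\kappa_1>0$, depending only on $L$, with the following property. Consider a mixed flow that is admissible down to $n_0\leq M/6$. Then the Jacobian of $(g_{n_0},\mu_{n_0})$ with respect to $(g,m)$ is invertible. If $(g,m)$ vary with $s$ so that $g_{n_0}$ and $\mu_{n_0}$ stay constant, then
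\[
\Big|\frac d{ds}\E f(X_{2n_0})\Big|\leq\eps^{\kappa_1}L^{8n_0},\qquad\Big|\frac{dc_n}{ds}\Big|\leq\eps^{\kappa_1}\quad(n_0\leq n<2n_0),
\]
for every smooth $f$ whose first and second partial derivatives are bounded by $1$.
\end{proposition}

\begin{proof}
Fix $\fp,\fq$. A dot denotes the derivative in a direction $(\dot s,\dot g,\dot m)$, and we set $\sigma=|\dot s|+|\dot g|+L^{-2M}|\dot m|$. Tensors $Y,Z$ of orders one and two \emph{represent the variation} at level $n$ if, for all $f$,
\[
\big(\E f(X_n)\big)^{\textstyle\cdot}=\E\{f'(X_n)\cdot Y+f''(X_n)\cdot Z\}.
\]
Taking $f$ linear and then quadratic shows that
\begin{equation}\label{eq:rep}
\E Y=\dot\mu_nT_1+Y^\circ,\qquad\dot g_n=2\Sigma(Z)+O(\sqrt\gamma)\|Y-\E Y\|_*,
\end{equation}
where $Y^\circ$ has symbol $O(|p|^4)$.

\emph{Starting level.} Let $n=M-O(1)$. We represent the derivative in $g$ by the Gaussian identity $\partial_g\E h(\sqrt g\,\xi)=\frac12\E\,{\rm tr}\,h''(\sqrt g\,\xi)$, and the other derivatives by the chain rule. The traces are finite because $\xi$ is mollified. This gives $\|Y\|_*+\|Z\|_*\leq C\sigma$ and
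\begin{equation}\label{eq:init}
\|Z\|_*\leq C|\dot g|,\qquad\Sigma(Z)=\tfrac12\dot g+O(\sqrt\gamma\sigma),\qquad\dot\mu_n=L^{-2n}\dot m+O(|\dot g|+\sqrt\gamma\sigma).
\end{equation}

\emph{Integration by parts.} Representations are not unique, and we use this to move most of $\tilde Y=Y-\E Y$ into $Z$. Let $v=\|\tilde Y\|_*$ and let $b$ be a large constant. Define $Y^\flat(e)$ by clipping $1_{d(e)\leq b}\E_{e,b}\tilde Y(e)$ to $[-bv,bv]$ and subtracting the mean. The remainder $Y^\sharp=\tilde Y-Y^\flat$ is centered and satisfies
\begin{equation}\label{eq:sharp}
\|Y^\sharp\|_*\leq Cv,\qquad\|Y^\sharp\|_1\leq Cv/b,
\end{equation}
with $C$ absolute. Let $P_t$ be the Ornstein--Uhlenbeck semigroup and $h(e)=\int_0^\infty\sD P_tY^\flat(e)\,dt$. Then $\E\{Y^\flat(e)G\}=\E(h(e),\sD G)$ for every smooth functional $G$ \cite{NP}. By Mehler's formula, $\|h(e)\|\leq Cbv$. Moreover $h(e)$ depends on, and is supported in, the region within distance $b$ of $e$. We may therefore remove $Y^\flat$ from $Y$ if we add $(h(e),\sD X_n(e'))$ to $Z(e,e')$. By lemma \ref{lem:marg}(c), the added tensor has norm at most $C_b\sqrt\gamma\,v$.

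\emph{Transport.} Let $F$ be the next $k$ steps of the flow. The variation at level $n-k$ is represented by
\[
F'Y+F''Z+\sum_i\dot c_i\,\partial_{c_i}F,\qquad(F'\otimes F')Z.
\]
Differentiating the definitions of the $c_i$ in turn gives $\dot c_i=O_k(\|Y\|_*+\|Z\|_*)$. We also have $\partial_{c_i}F=-A+O_k(\sqrt\gamma)$ and $F'=\cL^k+O_k(\sqrt\gamma)$. The multiples of $A$ cancel in total, by \eqref{eq:rep}. By \eqref{eq:sharp} and lemma \ref{lem:LY},
\[
\|F'Y^\sharp\|_*\leq(C2^{-k/2}+C_k/b)v,\qquad\E F'Y^\sharp=O_k(\sqrt\gamma)v.
\]
We fix $k$ and then $b$ large, depending only on $L$.

We now alternate the two operations, on blocks of $k$ levels ending at $n_0$. After $j$ blocks, set
\[
\mathsf a_j=\dot\mu,\qquad\mathsf m_j=\Sigma(Z),\qquad\mathsf z_j=\|Z^\bullet\|_*,\qquad\mathsf u_j=\|Y^\circ\|_*+\|\tilde Y\|_*.
\]
Let $\mathsf s_j$ be the sum of their absolute values, and $\mathsf r_j=|\mathsf m_j|+\mathsf z_j+\sqrt\gamma\,\mathsf s_j$. The bounds above, \eqref{eq:lin1} and lemma \ref{lem:marg}(a) give
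\begin{equation}\label{eq:hyp}
\begin{aligned}
|\mathsf m_{j+1}-\mathsf m_j|&\leq C\sqrt\gamma\,\mathsf s_j,&\qquad\mathsf z_{j+1}&\leq\tfrac14\mathsf z_j+C\sqrt\gamma\,\mathsf s_j,\\
|\mathsf a_{j+1}-L^{2k}\mathsf a_j|&\leq C\mathsf r_j,&\mathsf u_{j+1}&\leq\tfrac14\mathsf u_j+C\mathsf r_j.
\end{aligned}
\end{equation}
Suppose that $\dot g_{n_0}=\dot\mu_{n_0}=0$. At the last block, $\mathsf a=0$ and $|\mathsf m|\leq C\sqrt\gamma\,\mathsf s$. Let $\bar{\mathsf s}=\max_j2^j\mathsf s_j$. Solving the left column of \eqref{eq:hyp} backward and the right column forward, we obtain in turn
\begin{gather*}
2^j|\mathsf m_j|\leq C\sqrt\gamma\,\bar{\mathsf s},\qquad2^j(\mathsf z_j+|\mathsf a_j|)\leq C(\mathsf z_0+\sqrt\gamma\,\bar{\mathsf s}),\qquad
2^j\mathsf u_j\leq C(\mathsf u_0+\mathsf z_0+\sqrt\gamma\,\bar{\mathsf s}).
\end{gather*}
Hence $\bar{\mathsf s}\leq C\sigma$. The bounds at $j=0$ and \eqref{eq:init} give first $|\dot g|\leq C\sqrt\gamma\sigma$, and then $L^{-2M}|\dot m|\leq C\sqrt\gamma\sigma$. So $\sigma\leq2|\dot s|$. With $\dot s=0$, this proves that the Jacobian is invertible. With $\dot s=1$, it gives $\mathsf s_j\leq C2^{-j}$, and the estimates follow with $\eps^{\kappa_1}=2^{-M/2k}$.
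\end{proof}

\section{Analysis of the bound states}\label{sec:bound}

In this section the flow is admissible and unmixed.

\subsection{Probability of an irregular site}

\begin{proposition}\label{prop:LD}
If $n\geq n_0$ and $L^n\geq1/\gamma$, then a given site is irregular for $X_n$ with probability at most $\exp(-4.8\pi^2/g_n)+\eps^{100}$.
\end{proposition}

\begin{proof}
Below, $\Lambda$ is a set of at most $\gamma^{-1/10}$ entries, and a tilde denotes centering.

\emph{Step 1: the nearly Gaussian part.} Take $k'$ with $L^{k'}\asymp\gamma^{-10}$ and write
\[
\tilde X_n=G_n+R_n,\qquad G_n=\cL^{k'}\tilde X_{n+k'},\qquad R_n=\sum_{0\leq i<k'}\cL^i\tilde\cN_{n+i}.
\]
If $n+k'>N$, we stop the sum at $\cN_N=X_N-T[\hat V]$ and take $G_n=\cL^{N-n}T[\tilde V]$. The decomposition then holds up to $O(\eps)$ on the event $\hat V=V$.

Let $\lambda$ be supported in $\Lambda$ with $\sum|\lambda_e|\leq1$, and set $\sigma_\lambda=\|\sum\lambda_{xy}\psi_x\psi_y\|_2$, computed for the periodized function. We claim that for $|u|\leq\gamma^{-2}$,
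\begin{equation}\label{eq:mgf}
\ln\E e^{u\lambda\cdot G_n}\leq\tfrac12u^2\big(g_n\sigma_\lambda^2+o(\gamma)\big)+1.
\end{equation}
If $n+k'>N$, this holds because $G_n$ is Gaussian, $|\hat\rho|\leq1$, and $g=g_n+o(\gamma)$.

Otherwise the variance is given by \eqref{eq:lin}. Put $\ell=L^{k'}$ and $b=\gamma^{-1/10}$. By locality, up to a deterministic error $O(\gamma^{10})$, $\lambda\cdot G_n$ is a sum of at most $P=C|\Lambda|b^8\ell^4$ centered variables bounded by $a=C\ell^{-2}$. They have a dependency graph of degree less than $\Delta=Cb^8$. The $r$th cumulant of such a sum is at most $r^{r-2}(2\Delta)^{r-1}Pa^r$ \cite[Chapter 9]{FMN}. The cumulants of order $r\geq3$ therefore contribute $o(1)$ to \eqref{eq:mgf}.

\emph{Step 2: the remainder.} Suppose that, for some large constant $K_1$,
\begin{equation}\label{eq:subg}
\P(|X_i(e)|>t)\leq2e^{-t^2/K_1\gamma}\qquad\mbox{for all }e,\ t>0,
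\end{equation}
at all levels $i>n$. Fix $0<\iota\leq1/100$. We claim that for $s\geq\sqrt\gamma$,
\begin{equation}\label{eq:rest}
\P\Big(\sum_{e\in\Lambda}|R_n(e)|>s\Big)\leq\exp\Big(-\frac{c\,s\min(1,s/|\Lambda|)^\iota}{K_1\gamma}\Big),
\end{equation}
with $c>0$ independent of $K_1$.

By Taylor's formula, $|\cN_i(e)|$ is at most $C\gamma$ plus a summably weighted sum of squares of entries of $X_{i+1}$, or of values of $V$ if $i=N$. So it has sub-exponential norm at most $CK_1\gamma$. For a choice of signs, write $\sum_\Lambda\pm\cL^i\tilde\cN_{n+i}=\sum_ef_e\tilde\cN_{n+i}(e)$. Here
\[
|f_e|\leq CL^{-2i},\qquad\sum_{d(e)\leq b}|f_e|\leq Cb^4|\Lambda|L^{2i}.
\]
Let $s_i=s/4(i+1)^2$ and $b^8=C(L^i\max(1,|\Lambda|/s))^\iota$. By locality, replacing $\tilde\cN_{n+i}(e)$ by $1_{d(e)\leq b}\E_{e,b}\tilde\cN_{n+i}(e)$ changes the sum by at most $s_i$. The new terms form $Cb^8$ families of independent variables. By the inequalities of H\"older and Bernstein, their sum exceeds $s_i$ with probability at most
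\[
\exp\Big(-\frac c{b^8}\min\Big(\frac{s_i^2}{b^4|\Lambda|K_1^2\gamma^2},\ \frac{s_iL^{2i}}{K_1\gamma}\Big)\Big).
\]
Both exponents are at least of the size claimed in \eqref{eq:rest}, which exceeds $\gamma^{-1/3}$. We may thus sum over $i<k'$ and over the $2^{|\Lambda|}$ choices of signs.

\emph{Step 3: proof of \eqref{eq:subg}.} Let $F$ be the $k$ steps of the flow leading to level $n$, and let $\sqrt\gamma\leq t\leq D_0$. By \eqref{eq:wk} and boundedness, for each entry $e$ there is a set $\Lambda$ with $|\Lambda|\leq CL^{9k}t^{-1/20}$ such that, for all $X'\in\cX$,
\begin{equation}\label{eq:lip}
|X_n(e)-F(X')(e)|\leq\sum_{e'\in\Lambda}\omega_{e'}|X_{n+k}(e')-X'(e')|+t/4.
\end{equation}
The weights are deterministic, with $\omega_{e'}\leq C2^{-k}$ and $\sum\omega_{e'}\leq C_k$.

Take $X'=0$. Both $F(0)$ and the contribution of $\E X_{n+k}$ are $o(t)$. By \eqref{eq:mgf} and Jensen's inequality, $\sum\omega_{e'}|G_{n+k}(e')|$ exceeds $t/4$ with probability at most $6e^{-t^2/C_k\gamma}$. Choose $\iota$ with $L^{9\iota}\leq\sqrt2$, and apply \eqref{eq:rest} with $s=2^kt/4C$. This gives
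\begin{equation}\label{eq:rest2}
\P\Big(\sum\omega_{e'}|R_{n+k}(e')|>t/4\Big)\leq\exp\big(-c\,2^{k/2}t^2/K_1\gamma\big).
\end{equation}
We fix $k$ with $c2^{k/2}\geq10$, and then take $K_1$ large. This proves \eqref{eq:subg} at level $n$ for $t^2\geq K_1\gamma\ln2$, and it is trivial for smaller $t$. At the first $k$ levels, \eqref{eq:subg} holds because $|X_n(e)|$ is at most $O(\gamma)$ plus a weighted average of $C_k|V|$. So \eqref{eq:subg} holds at all the levels considered.

\emph{Step 4: the sharp constant.} Now $K_1$ is fixed. We use \eqref{eq:lip} with a larger $k$ and with $t=\theta_0$, for the finitely many entries in the definition of a regular site. Let $\Lambda$ be the union of the corresponding sets. We choose $k$ so that the right side of \eqref{eq:rest2} is at most $e^{-5\pi^2/g_n}$.

Let $\mathcal K\subset\Rm^\Lambda$ be the set of restrictions of $T[v]$ with $\|v\|_2^2\leq10\pi^2$. It is compact and convex, and its support function is $\sqrt{10}\,\pi\sigma_\lambda+o(1)$. The points at $\ell^1$ distance more than $1$ from $\mathcal K$ are covered by finitely many half-spaces at positive distance from $\mathcal K$. By \eqref{eq:mgf} and Chernoff's bound, $G_{n+k}$ lies in one of them with probability at most $C_ke^{-5\pi^2/g_n}$.

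Outside these events, take $X'=T[v]$ in \eqref{eq:lip}, where $T[v]$ is within distance $1$ of $G_{n+k}$ on $\Lambda$. By \eqref{eq:stable} and lemma \ref{lem:step}(c), $F(X')$ differs from the stable matrix $\cR_{L^k}(X')$ by $O_k(\gamma)$. So $X_n$ differs from that matrix by at most $\theta_0/2+C2^{-k}+o(1)\leq\theta_0$ on the entries considered. The site is regular.

At the first $k$ levels we argue directly. Let $\mathcal B$ be a ball around the site, with large fixed radius in the units of level $N$. The norm $\|V1_{\mathcal B}\|_2$ has mean $O(\sqrt\gamma)$ and is $\sqrt g$-Lipschitz in the white noise. It exceeds $\sqrt{10}\,\pi$ with probability at most $e^{-4.9\pi^2/g}$. Otherwise $\cR_\infty(\hat V1_{\mathcal B})$ is stable, and locality shows that the site is regular.
\end{proof}

\subsection{Removal of the truncation}\label{sec:removal}

An \textbf{observable} of a family of operators $G(z)$ is a function
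\[
F(G)=F_0\big((f_1,G(z_1)f_1),\ldots,(f_r,G(z_r)f_r)\big).
\]
Here $r$ is fixed, the $f_j$ are real, $\im z_j>0$, and the quantities $\|F_0\|_{C^2}$, $\|f_j\|_{H^1}$, $|z_j|$, $1/\im z_j$ are bounded by a fixed power of $1/\gamma$. In this subsection we write $F(H)$ when $G(z)=(H-z)^{-1}$.

\begin{proposition}\label{prop:remove}
Suppose that $n_0\geq cM$ for a fixed $c>0$, and that $1/g_n\geq0.99\,n\ln L/2\pi^2$ for $n\geq n_0$. Then, for every observable with $f_j\in\cV_{n_0}$,
\[
|\E F(H_\eps)-\E F(H^{(n_0)})|\leq L^{-n_0/4}.
\]
\end{proposition}

\begin{proof}
We compare $H^{(n)}$ and $H^{(n-1)}$ for $n_0<n\leq N$. Set $h=L^{-n}$. By proposition \ref{prop:LD}, a site is irregular with probability at most $h^{7/3}$.

Fix a small $\iota>0$, and let $b=\eps^{-\iota}$ and $t_0=\eps^{2\iota}$. We write $\preceq$ for an inequality up to a factor $\eps^{-C\iota}$ and an additive error $O(\eps^{50})$. Events of probability $O(\eps^{100})$ may be discarded. By \eqref{eq:Bop}, we may thus use $\hat V=V$ and $\max_i\|B_i\|\leq\eps^{-\iota}$ in pathwise estimates. We treat one pair $(f,z)$; for several pairs the bounds add.

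We first record that the objects of section \ref{sec:eff} have short range. In the Leibniz rule for $\cE_{i-1}=L^{-1}\cE_i\Psi_i$, the term with all $j$ commutators on $\cE_i$ carries the factor $L^{-j}\|L^{-1}\Psi_i\|\leq\frac12$. By induction on $j$ and \eqref{eq:chol}, with coordinates measured in units of $h$,
\begin{equation}\label{eq:range}
\|\ad^j\cE_n\|^2+h^{-2}\|\ad^j\bGamma_n\|\leq C_j\max_{i\geq n}\|B_i\|.
\end{equation}

\emph{Step 1: reduction to one site.} Let $\pi_x$ be the projection on the $x$th basis vector of $\cV_n$, and set $\mathbf W_x=\frac12\alpha_n^{-1}h^{-2}(\pi_xW_n+W_n\pi_x)$. Let $\theta_x$ be independent Bernoulli variables of parameter $s$, and let $\mathbf H=H^{(n)}+\sum_x\theta_x\mathbf W_x$. Then
\begin{equation}\label{eq:russo}
\Big|\frac d{ds}\E F(\mathbf H)\Big|\leq\sum_x\E\,\delta_x,\qquad\delta_x=\big|F(\mathbf H|_{\theta_x=1})-F(\mathbf H|_{\theta_x=0})\big|.
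\end{equation}
Fix $x$. Let $E$ be the event that the conditional expectation of $\mathbf W_x$, given the noise within distance $bh$ of $hx$, has norm larger than $\eps^{100}$. By locality and lemma \ref{lem:step}(c), $\P(E)\preceq h^{7/3}$. Outside $E$, $\delta_x$ is negligible.

\emph{Step 2: a variable with bounded conditional density.} Let $\mathcal B$ be the ball of radius $10bh$ around $hx$, and set $\phi=h^{-2}\rho_\eps*1_{\mathcal B}$. Separating the component of $\xi$ along $1_{\mathcal B}$ from its orthogonal part $\xi^\perp$, we write $H_\eps=H^\perp+t\phi$. The variable $t$ is Gaussian, with variance of order $gb^{-4}$. In particular we may assume $|t|\leq1$.

Let $\mathcal O$ be generated by $\xi^\perp$, the $\theta_y$, and the matrices $O_i$ for $i\geq n$. All the $W_i$ with $i\geq n$ are $\mathcal O$-measurable. Therefore $\mathbf H=\mathbf K+t\phi$ with $\mathbf K$ measurable with respect to $\mathcal O$.

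The auxiliary noise ensures that $t$ is still random given $\mathcal O$. Let $\varpi$ be the density of an entry of $\beta$. It is smooth and compactly supported. The change of variables from the $\beta_i$ to the $O_i$ is triangular. So the conditional density of $t$ is proportional to its Gaussian density times $\prod_{i,e}\varpi(O_i(e)-X_i(e))$, where $e$ runs over the independent band entries. Its logarithmic derivative is
\[
\mathfrak s=-\frac t{{\rm Var}\,t}-\sum_{i,e}\frac{\varpi'}{\varpi}(\beta_i(e))\,\partial_tX_i(e),\qquad\partial_tX_i=-\alpha_iL^{-2i}\cE_i^*\vartheta'(V/c_0)\phi\,\cE_i,
\]
where $\partial_t$ is taken with the $O$'s fixed.

The entries of $\partial_tX_i$ are at most $CL^{2(n-i)}\max_j\|B_j\|$. By \eqref{eq:range}, they decay rapidly away from a ball containing $Cb^4L^{4(i-n)}$ sites. Hence $\sum_e|\partial_tX_i(e)|^2\leq Cb^4\max_j\|B_j\|^2$. The variables $(\varpi'/\varpi)(\beta_i(e))$ are centered, have all moments, and are independent of each other and of $\partial_tX_i$. By the Marcinkiewicz--Zygmund inequality and \eqref{eq:Bop}, $\|\mathfrak s\|_{L^\fq}\preceq1$ for every $\fq$. A density is bounded by the integral of the modulus of its derivative. So the conditional density of $t$ is at most $\E\{|\mathfrak s|\mid\mathcal O\}$, which is $\preceq1$ outside a negligible event.

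\emph{Step 3: averaging over $t$.} Call an operator \emph{dominated} if it equals $\phi^{1/2}T\phi^{1/2}+O(\eps^{100})$ with $\|T\|\preceq1$. The operator $\mathbf W_x$ is dominated. Consider operators $\bM,\bM'$ with imaginary parts at most $-\im z$. If $\im\bM\leq-t_0\phi$, then $\|\phi^{1/2}\bM^{-1}\phi^{1/2}\|\leq1/t_0$. If also $\bM'-\bM$ is dominated, the resolvent identity gives
\begin{equation}\label{eq:dom}
\|\phi^{1/2}\bM^{-1}f\|\preceq\|\phi^{1/2}\bM'^{-1}f\|.
\end{equation}

Let $\mathbf G_t=(\mathbf K+t\phi-z)^{-1}$, $\mathbf G_a=\mathbf G_{-it_0}$, and $\mathcal D=\|\phi^{1/2}\mathbf G_af\|^2$. By \eqref{eq:dom}, the two values of $\theta_x$ give comparable values of $\mathcal D$, and values of $(f,\mathbf G_af)$ that differ by $\preceq\mathcal D$. For either value,
\[
\mathbf G_t-\mathbf G_a=-(t+it_0)\mathbf G_a\phi\mathbf G_a+(t+it_0)^2\mathbf G_a\phi\,\mathbf G_t\,\phi\mathbf G_a.
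\]
For a fixed vector $v$, the function $t\mapsto(v,\phi^{1/2}\mathbf G_t\phi^{1/2}v)$ is analytic in $\im t<0$. There it has non-negative imaginary part and modulus at most $\|v\|^2/|\im t|$. It is thus the Cauchy transform of a measure of mass at most $\|v\|^2$. By Kolmogorov's weak type inequality, its modulus exceeds $\lambda$ on a set of real $t$ of measure at most $C\|v\|^2/\lambda$. After polarization we get
\[
\int_{-1}^1\min\big(1,|(f,(\mathbf G_t-\mathbf G_a)f)|\big)\,dt\leq C\mathcal D(1+|\ln\mathcal D|)\preceq\mathcal D.
\]
By step 2, $\E\{\delta_x\mid\mathcal O\}\preceq\mathcal D$. We use this on the $\mathcal O$-measurable event $\|\mathbf W_x\|>2\eps^{100}$, which is contained in $E$. Thus
\begin{equation}\label{eq:weg}
\E\,\delta_x\preceq\E\{1_E\mathcal D\}.
\end{equation}

\emph{Step 4: decoupling.} Resample the noise and the $\theta_y$ within distance $bh$ of $hx$. The resulting operator $\mathbf H'$ has the law of $\mathbf H$ and is independent of $E$. Set $\bM=\mathbf H-it_0\phi-z$ and $\bM'=\mathbf H'-it_0\phi-z$.

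Let $\bGamma$ invert the compression of $\bM$ to $\cV_n^\perp$. Let $\cE$ and $\mathbf S$ be the extension operator and the Schur complement of $\bM$, both composed with the projection on $\cV_n$. Define $\cE',\mathbf S'$ similarly for $\bM'$. Since $\|\bGamma_n(it_0\phi+z)\|\ll1$, a Neumann series shows that $\bGamma,\cE,\cE'$ obey bounds of the form \eqref{eq:range}. It also shows that $h^2\|\mathbf S\|\preceq1$ and $h^2\|\mathbf S'\|\preceq1$. We have
\[
\cE-\cE'=-\bGamma(\bM-\bM')\cE',\qquad\mathbf S-\mathbf S'=\cE^t(\bM-\bM')\cE'.
\]
By locality, $\bM-\bM'$ is supported within distance $2bh$ of $hx$, up to an error smaller than any power of $\eps$. So the two differences are supported, in the same sense, in the region where $\phi=h^{-2}$. Hence $h^{-2}(\cE-\cE')$ and $\mathbf S-\mathbf S'$ are dominated.

Let $u=\bM^{-1}f$ and $u'=\bM'^{-1}f$. Since $f\in\cV_n$, we have $u'=\cE'u'$ and $\mathbf S'u'=f$. Applying $\bM$ to $\cE u'$ gives
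\[
u=u'+(\cE-\cE')u'-\bM^{-1}(\mathbf S-\mathbf S')u'.
\]
Together with two applications of \eqref{eq:dom}, this yields
\[
\mathcal D\preceq\|\phi^{1/2}u\|^2\preceq\|\phi^{1/2}u'\|^2\preceq\|\phi^{1/2}(\mathbf H'-z)^{-1}f\|^2.
\]
The last quantity is independent of $E$. So \eqref{eq:weg} gives
\[
\E\,\delta_x\preceq h^{7/3}\,\E\|\phi^{1/2}(\mathbf H-z)^{-1}f\|^2.
\]
The sum over $x$ of the functions $\phi$ is $\preceq h^{-2}$, and $\|(\mathbf H-z)^{-1}\|\leq1/\im z$. Thus the right side of \eqref{eq:russo} is $\preceq h^{1/3}$. We integrate in $s$, sum over $n>n_0$, and take $\iota$ small.
\end{proof}

\section{Continuum limit and non-Gaussian fluctuations}\label{sec:limit}

We now combine the preceding results to prove the two theorems.

\subsection{Comparison of two cutoffs}

Let $\eta>0$ be small and $K=50/\eta$. For $\eps=L^{-M}$, let $n_0=n_0(M)$ be the power of two in $(\eta M/2,\eta M]$. With a flow we associate the normalized resolvent
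\[
\mathbf G(z)=(\alpha_{n_0}H_\eps-z/\nu_{n_0})^{-1}.
\]

\begin{proposition}\label{prop:comp}
There are $\eta,\kappa>0$, depending only on $L$, with the following property. Let $\rho,\rho'$ be mollifiers, let $M$ be large, and let $\eps/L\leq\eps'\leq\eps=L^{-M}$. Suppose that the flow of $(\rho,\eps,g,m)$ is admissible down to $n_0$, with
\begin{equation}\label{eq:match}
|\mu_{n_0}|\leq\gamma^{4/5},\qquad0.995\,n_0\leq\frac{2\pi^2}{g_{n_0}\ln L}\leq2M.
\end{equation}
Then there are $g',m'$ such that the flow of $(\rho',\eps',g',m')$ is admissible down to $n_0$ and has the same $g_{n_0}$ and $\mu_{n_0}$. Moreover, for every observable,
\[
|\E F(\mathbf G)-\E F(\mathbf G')|\leq\eps^\kappa.
\]
\end{proposition}

\begin{proof}
By proposition \ref{prop:univ} and the implicit function theorem, we can increase $s$ from $0$ in the mixed flow while keeping $g_{n_0}$ and $\mu_{n_0}$ fixed. By \eqref{eq:run} and \eqref{eq:muback}, condition \eqref{eq:match} keeps all the admissibility inequalities satisfied with a margin. So the curve extends to $s=1$, and this defines $(g',m')$. By \eqref{eq:run}, the hypothesis of proposition \ref{prop:remove} holds at both ends.

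At either end we make four approximations. Each has an error bounded by a fixed negative power of $L^{n_0}$. First we project the $f_j$ on $\cV_{n_0}$. Second, we replace $H_\eps$ by $H^{(n_0)}$, using proposition \ref{prop:remove}. Third, the Schur complement of $H^{(n)}-z$ on $\cV_n$ is
\begin{equation}\label{eq:schurz}
\alpha_n^{-1}L^{2n}(A-X_n)-zB_n-z^2\cE_n^*\bGamma_n(1-z\bGamma_n)^{-1}\cE_n.
\end{equation}
At $n=n_0$, the last term is $O(L^{-n_0})$ outside a negligible event, by \eqref{eq:range} and \eqref{eq:Bop}. We drop it.

Fourth, let $\bar B_n$ solve the recursion of $B_n$, started from $T_1$ at level $2n_0$. Let $\bar\nu=\Sigma(\bar B_{n_0})$. The tensor $Z_n=B_n/\nu_{n_0}-\bar B_n/\bar\nu$ is bounded at level $2n_0$, and $\Sigma(Z_{n_0})=0$. By lemma \ref{lem:marg}(a), it obeys the first line of \eqref{eq:hyp}. Solving as there gives $\|Z_n\|_*\leq C2^{-(2n_0-n)/k}$ for one pair $(\fp,\fq)$, with $k\geq3$ depending only on $L$. Lemma \ref{lem:LY} extends this bound to every larger $\fq$ with the same rate. So the operator norm of $Z_{n_0}$ has mean at most $C2^{-n_0/2k}$. We may therefore replace $\mathbf G(z)$ by
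\begin{equation}\label{eq:final}
\big(L^{2n_0}(A-X_{n_0})-z\bar B_{n_0}/\bar\nu\big)^{-1}.
\end{equation}

The matrix \eqref{eq:final} is defined for the mixed flows too. Its norm is at most $C/\im z$, because $\bar B_{n_0}\geq1$ and $\bar\nu\leq C$. After averaging over the $\beta_n$ with $n\leq2n_0$, an observable of \eqref{eq:final} is a function of $X_{2n_0}$, of $\bar\nu$, and of the $c_n$ with $n_0\leq n<2n_0$. By lemma \ref{lem:step}(a), its first two derivatives are at most $L^{C_1n_0}$, with $C_1$ depending only on $L$. The constant $\bar\nu$ is itself the expectation of a function of $X_{2n_0}$ and the $c_n$ with such bounds. By proposition \ref{prop:univ}, the expectation of the observable changes by at most $\eps^{\kappa_1}L^{(2C_1+9)n_0}$ between $s=0$ and $s=1$. This is at most $\eps^{\kappa_1/2}$ if $\eta$ is small.
\end{proof}

\subsection{Proof of theorem \ref{thm:conv}}

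Fix a reference mollifier and a large integer $M_0$. We start from the subcritical model
\[
\eps=L^{-M_0},\qquad g=\pi^2\gamma.
\]
Recall that $\mu_N=L^{-2N}m+O(\gamma)$ and $\mu_{n-1}=L^2\mu_n+O(\gamma)$. By continuity, there are nested closed intervals of values of $m$ on which $\mu_n$ sweeps out $[-\gamma^{4/5},\gamma^{4/5}]$, successively for $n=N,\ldots,0$. Proposition \ref{prop:mom} and its proof propagate the other admissibility conditions from each level to the next. We obtain a value of $m$ whose flow is admissible down to level $0$, with
\begin{equation}\label{eq:seed}
\mu_0=0,\qquad|\mu_n|\leq C\gamma,\qquad\frac{2\pi^2}{g_n\ln L}=M_0+n+o(M_0).
\end{equation}

Call this operator $H_{[M_0]}$. Given $H_{[M]}$ with cutoff $L^{-M}$, let $H_{[M+1]}$ be the operator given by proposition \ref{prop:comp} with $\eps'=L^{-M-1}$ and the same mollifier.

We check that \eqref{eq:match} persists. The pair $(g_{n_0},\mu_{n_0})$ changes only when $n_0$ doubles, and $M$ roughly doubles between two such times. At a doubling, \eqref{eq:muback} gives $|\mu_{2n_0}|\leq C\gamma$. By \eqref{eq:run}, the quantity $2\pi^2/(g_{n_0}\ln L)$ increases by $n_0+o(n_0)$. So this quantity equals $M_0+n_0$ up to an error that is at most $n_0/200$ if $M_0$ is large, and that is $o(n_0)$ as $M\to\infty$. The construction thus continues for all $M$. By \eqref{eq:run} again, the bare couplings satisfy $g|\ln\eps|\to2\pi^2$.

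Set $G_M(z)=(a_MH_{[M]}-b_Mz)^{-1}$, with $a_{M_0}=b_{M_0}=1$. Since
\[
(aH_\eps-bz)^{-1}=\frac{\alpha_{n_0}}a\,\mathbf G\Big(\frac{\alpha_{n_0}}a\,b\nu_{n_0}z\Big),
\]
we define $a_{M+1}$ and $b_{M+1}$ by requiring that $a/\alpha_{n_0}$ and $b\nu_{n_0}$ agree for the two models compared. These two quantities also change only when $n_0$ doubles.

At a doubling, the first is multiplied by $1+O(M^{-1/2})$, by \eqref{eq:run}. Hence $a_M$ converges to some $a_\infty>0$. The second is multiplied by $(g_{2n_0}/g_{n_0})^{1/4}e^{o(1)}=2^{-1/4+o(1)}$, by lemma \ref{lem:marg}(b). Since $1\leq\nu_{n_0}\leq C$, we get $b_M=M^{-1/4+o(1)}$.

Proposition \ref{prop:comp} now gives
\begin{equation}\label{eq:cauchy}
|\E F(G_{M+1})-\E F(G_M)|\leq L^{-\kappa M}.
\end{equation}
The probability measures on $\mathbb C^r$ are complete for the norm dual to $C^2_b$. So the finite dimensional laws of $G_M$ converge, at the rate $L^{-\kappa M}$, to those of a family $G_\infty$. Off-diagonal matrix elements are recovered by polarization.

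Now take any mollifier and any small cutoff. Choose $M$ so that the cutoff lies in $(L^{-M-1},L^{-M}]$, and compare with $H_{[M]}$ by proposition \ref{prop:comp}. This defines $g_\eps$ and $m_\eps$, and the same matching rule defines $a_\eps\to a_\infty$ and $b_\eps$. The family $(a_\eps H_\eps-b_\eps z)^{-1}$ converges in law to $G_\infty$ at the rate $O(\eps^\kappa)$. The theorem follows with $\tau_\eps=b_\eps/a_\eps$ and $\cG=a_\infty G_\infty$. \qed

\subsection{Proof of theorem \ref{thm:nongauss}}

We show that the conclusion holds for all large $M_0$. Let $\gamma=1/(M_0\ln L)$ and $z=i\gamma$, and consider the flow of $H_{[M_0]}$.

With probability tending to one as $M_0\to\infty$, all sites at all levels are regular. Indeed, for $L^n\geq1/\gamma$, proposition \ref{prop:LD} and \eqref{eq:seed} bound the expected number of irregular sites by
\[
L^{4n-2.4(M_0+n)+o(M_0)}\leq L^{-M_0/2}.
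\]
For $L^n<1/\gamma$, we use that the zero matrix is stable, together with \eqref{eq:mom} and Markov's inequality with a large $\fq$.

On this event all the $W_n$ vanish, so $H_{[M_0]}=H^{(0)}$. By \eqref{eq:chol} and \eqref{eq:Bop}, $\|B_0\|$ and $\|\bGamma_0\|$ are bounded in probability. Since $\cV_0$ consists of the constants, \eqref{eq:schurz} gives
\[
\frac1{(1,G_{M_0}(i\gamma)1)}=-\sqrt\gamma\,\big(\omega+o(1)\big)\quad\mbox{in probability},\qquad\omega=\gamma^{-1/2}\sum_yX_0(0,y).
\]
By \eqref{eq:seed} and \eqref{eq:mom}, the real variable $\omega$ has mean zero, variance $2\pi^2+o(1)$, and bounded fourth moment. Along any sequence $M_0\to\infty$ there is therefore a subsequence on which $\omega$ converges in law to a real variable $\omega_\infty$ with mean zero and variance $2\pi^2$. Summing \eqref{eq:cauchy} over $M\geq M_0$, we find that $\sqrt\gamma\,G_\infty(i\gamma;1,1)$ converges in law to $-1/\omega_\infty$ on the Riemann sphere.

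Suppose that these variables were Gaussian, possibly degenerate, along the sequence. A limit on the Riemann sphere of Gaussian laws is either Gaussian or the point mass at infinity. The second case is excluded because $\omega_\infty$ is not identically zero. So $1/\omega_\infty$ would be a real Gaussian variable, and it is not constant because $\omega_\infty$ is not. But the reciprocal of such a variable has infinite second moment, whereas $\E\omega_\infty^2=2\pi^2$. This contradiction proves the theorem. \qed

\end{document}
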